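\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\CPb}{\overline{\mathbb{C}P^2}}
\newcommand{\PP}{\mathbb{C}P^1}

\begin{document}

\title[Small exotic 4-manifolds by replacing plumbings]{Exotic $\CP\#2\CPb$ and $\CP\#3\CPb$ by Symplectically Replacing Plumbings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a minimal symplectic exotic $\CP\#2\CPb$ by cutting one star-shaped plumbing out of a rational surface and gluing in a filling of Euler characteristic 2. We also obtain a minimal symplectic exotic $\CP\#3\CPb$ from a rational surface by a sequence of Fintushel--Stern rational blowdowns. The smallest manifold previously reached by operations of this kind was an exotic $\CP\#4\CPb$. Both examples are sums of two rational orbifolds along an orbifold sphere, and no torus surgery is used.
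\end{abstract}

\maketitle

\section{Introduction}

A negative-definite configuration of symplectic spheres in a 4-manifold can be exchanged for any other convex filling of the contact boundary of its neighborhood \cite{etnyre}. When the new filling is smaller, this lowers $b_2^-$ and keeps the manifold symplectic. The basic example is the rational blowdown of Fintushel and Stern \cite{fs}, extended by Park \cite{parkgen} and made symplectic by Symington \cite{sym1,sym2}, in which the new filling is a rational homology ball. Karakurt and Starkston \cite{ks} used other fillings of star-shaped plumbings, and Simone \cite{simone} organized such operations by Euler characteristic.

\begin{definition}[\cite{simone}]
Let $P$ be a negative-definite symplectic plumbing with strongly convex boundary. A \textit{$k$-replacement} of $P$ is a minimal, negative-definite, strong symplectic filling $B$ of the contact manifold $\partial P$ with $\chi(B)=k$ and $b_3(B)=0$.
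\end{definition}

These operations were developed largely in order to turn a rational surface into an exotic $\CP\#m\CPb$ with $m$ as small as possible. Rational blowdowns gave $m=7$ in work of Park \cite{park}, $m=6$ in work of Stipsicz and Szab\'o \cite{ss}, and $m=5$ in \cite{pss,pps}. Simone \cite{simone} reached $m=6$ with a 2-replacement. Baykur, Korkmaz and Simone \cite[Question 2]{bks} asked whether rational blowdowns can give $m<5$ and, if so, how small $m$ can be. Reyes and Urz\'ua \cite{ru} then obtained $m=4$. To our knowledge, no replacement of plumbings in a rational surface has gone further. Symplectic examples with $m=3$ \cite{ap1,bk} and $m=2$ \cite{ap2} have been known since 2007, but they come from sums along genus 2 surfaces and from surgeries and sums along tori. We know of no symplectic example in the literature with $m<2$.

Our first result is that a single 2-replacement closes this gap.

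\begin{theorem}\label{thm:two}
Let $P$ be the plumbing of spheres along the tree
\begin{center}
\begin{tikzpicture}[scale=1.05,v/.style={circle,fill,inner sep=1.6pt}]
\node[v] (c) at (0,0) {};
\node at (0,0.75) {\small $-5$};
\foreach \y in {1.35,0.45,-0.45,-1.35}{
 \draw (c)--(-1.8,\y) node[v,label=left:{\small $-3$}]{};}
\foreach \y in {1.35,0.45,-0.45}{
 \draw (c)--(1.8,\y) node[v,label=above:{\small $-2$}]{}
 --(3,\y) node[v,label=above:{\small $-2$}]{};}
\draw (c)--(1.8,-1.35) node[v,label=above:{\small $-3$}]{}
 --(3,-1.35) node[v,label=above:{\small $-2$}]{}
 --(4.2,-1.35) node[v,label=above:{\small $-3$}]{};
\end{tikzpicture}
\end{center}
There are a symplectic embedding of $P$ in $\CP\#15\CPb$ and a 2-replacement $B$ of $P$ such that
$$X_2=(\CP\#15\CPb\setminus\operatorname{int}P)\cup B$$
is a minimal symplectic 4-manifold that is homeomorphic but not diffeomorphic to $\CP\#2\CPb$. Its symplectic form represents its canonical class.
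\end{theorem}

Our second result lowers the bound in the question of Baykur, Korkmaz and Simone to $m=3$. It uses only one of the original Fintushel--Stern configurations.

\begin{theorem}\label{thm:three}
There is a minimal symplectic 4-manifold $X_3$, homeomorphic but not diffeomorphic to $\CP\#3\CPb$, that is obtained from $\CP\#19\CPb$ by eight successive symplectic rational blowdowns of the linear plumbing with weights $(-5,-2)$. The symplectic form may be deformed between the blowdowns.
\end{theorem}

\begin{remark}
In \cite{ru} the plumbings are disjoint configurations of complex curves. In Theorem \ref{thm:three} each plumbing is found in the manifold produced by the earlier blowdowns. We do not know whether rational blowdowns alone can reach $m=2$, or whether $X_2$ and $X_3$ are diffeomorphic to the manifolds of \cite{ap1,ap2,bk}.
\end{remark}

The idea is to treat the filling and the complement of the plumbing in the same way. Contracting the legs of a star-shaped plumbing leaves an orbifold sphere in a 4-orbifold, and our filling is the complement of such a sphere in a second orbifold. Both orbifolds are ruled with four multiple fibers, and the spheres are multisections of degrees 5 and 3. Each sphere has eight cone points, so the gluing can be varied by a braid. For a suitable braid, two relations force the fundamental group to be cyclic, and a third kills it.

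Section \ref{sec:sum} describes sums along orbifold spheres, and Section \ref{sec:blocks} constructs the orbifolds. In Section \ref{sec:exotic} we assemble $X_2$ and $X_3$, show that they are exotic, and prove Theorem \ref{thm:two}. Section \ref{sec:rbd} contains the proof of Theorem \ref{thm:three}.

\section{Sums along orbifold spheres}\label{sec:sum}

\subsection{Pairs}

\begin{definition}
A \textit{pair} $(Z,\Sigma)$ consists of a closed symplectic 4-orbifold $Z$ with isolated singular points and a closed symplectic 2-suborbifold $\Sigma$ containing all of them. Near each singular point we require $(Z,\Sigma)$ to be the quotient of $(\mathbb{C}^2,\{w=0\})$ by
$$(z,w)\mapsto(\zeta z,\zeta^{\ell}w),\qquad \zeta=e^{2\pi i/n},$$
where $0<\ell<n$ are coprime. Such a point has \textit{order} $n$ and \textit{type} $\ell/n$.
\end{definition}

Let $n/\ell=[d_1,\ldots,d_k]$ be the Hirzebruch--Jung continued fraction. Resolving a point of type $\ell/n$ replaces it by a chain of spheres with weights $(-d_1,\ldots,-d_k)$, the first of which meets $\Sigma$, and lowers $\Sigma^2$ by $\ell/n$. Only four types will occur:
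$$\tfrac13:(-3),\qquad \tfrac23:(-2,-2),\qquad \tfrac5{12}:(-3,-2,-3),\qquad \tfrac7{12}:(-2,-4,-2).$$
We use one symbol for a surface, its proper transforms and images, and its Poincar\'e dual. If the singular points on a component $\Sigma$ have orders $n_i$, the adjunction formula reads
$$(K_Z+\Sigma)\cdot\Sigma=\kappa(\Sigma),\qquad\text{where }\ \kappa(\Sigma)=-\chi(\Sigma)+\sum_i\Big(1-\frac1{n_i}\Big).$$
Here $\chi$ always denotes the Euler characteristic of the underlying space.

A projective surface and a curve with these local models give a pair, since every ample rational class contains an orbifold K\"ahler form. Any two K\"ahler forms give deformation equivalent pairs. Up to deformation, complex blowups and resolutions agree with their small symplectic counterparts, and the blowup of a pair at a smooth point of a connected $\Sigma$ does not depend on the point.

\subsection{The sum}

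We use the orbifold version of Gompf's symplectic sum \cite{gompf}, due to McCarthy and Wolfson \cite{mw} and to Mu\~noz \cite{munoz}. We describe it as the inverse of the symplectic cut \cite{lerman}.

The unit normal bundle $\pi:Y\to\Sigma$ of a pair is a smooth Seifert fibered 3-manifold. By the symplectic neighborhood theorem, a punctured neighborhood of $\Sigma$ is $Y\times(0,\epsilon)$ with the form
\begin{equation}\label{eq:collar}
\pi^*\omega_\Sigma+d(h\alpha).
\end{equation}
Here $\alpha$ is any connection form, and the coordinate $h\in(0,\epsilon)$ generates the action of $\mathbb{R}/\mathbb{Z}$ on $Y$. Adding $Y\times\{0\}$ to $Z\setminus\Sigma$ gives a compact symplectic manifold $Z^\circ$ with boundary $Y$.

Let $(Z_1,\Sigma_1)$ and $(Z_2,\Sigma_2)$ be pairs in which $\Sigma_1$ and $\Sigma_2$ are spheres. A \textit{matching} is an orientation-preserving orbifold diffeomorphism $\varphi:\Sigma_1\to\Sigma_2$ that takes each point of type $\ell/n$ to a point of type $1-\ell/n$. Suppose that we have a matching and that $\Sigma_1^2+\Sigma_2^2=0$. Rescale one form so that the two areas agree, and isotope $\varphi$ so that it preserves area. An orbifold circle bundle over a sphere is determined by its types and its Euler number. Hence $\varphi$ lifts to a diffeomorphism $Y_1\to Y_2$ that reverses the circle action, and the lift is unique up to isotopy. Put
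$$Z_1\#_\varphi Z_2=Z_1^\circ\cup Z_2^\circ .$$
With $\alpha=\alpha_1=-\alpha_2$ and $h=h_1=-h_2$, formula \eqref{eq:collar} holds on both sides of $Y$, so this is a closed symplectic \textit{manifold}. Its deformation class depends only on the deformation classes of the pairs and the isotopy class of $\varphi$.

\begin{lemma}\label{lem:sum}
Let $X=Z_1\#_\varphi Z_2$ and suppose that $\Sigma_1^2>0$.
\begin{enumerate}
\item $\chi(X)=\chi(Z_1)+\chi(Z_2)-4$ and $\sigma(X)=\sigma(Z_1)+\sigma(Z_2)$.
\item Restriction gives an isomorphism $H^2(X;\mathbb{R})\cong H^2(Z_1^\circ;\mathbb{R})\oplus H^2(Z_2^\circ;\mathbb{R})$. If $[\omega_i]=K_{Z_i}+\Sigma_i$ for $i=1,2$, then $[\omega_X]=K_X$.
\item Let $R$ be the resolution of $Z_2$, and let $P\subset R$ be the plumbing formed by $\Sigma_2$ and the exceptional chains. Then $P$ is negative-definite with strongly convex boundary, and $X=(R\setminus\operatorname{int}P)\cup B$ for a strong filling $B$ of $\partial P$ diffeomorphic to $Z_1^\circ$.
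\end{enumerate}
\end{lemma}

\begin{proof}
We have $\chi(Z_i^\circ)=\chi(Z_i)-2$, $\sigma(Z_1^\circ)=\sigma(Z_1)-1$ and $\sigma(Z_2^\circ)=\sigma(Z_2)+1$, which gives (1). Since $e=\Sigma_1^2$ is nonzero, $Y$ is a rational homology sphere, and the isomorphism in (2) follows from the Mayer--Vietoris sequence. If $[\omega_i]=K_{Z_i}+\Sigma_i$, both spheres have area $\kappa(\Sigma_1)=\kappa(\Sigma_2)$, so no rescaling is needed. The class $\Sigma_i$ vanishes on $Z_i^\circ$, so $[\omega_X]$ and $K_X$ have the same restrictions.

For (3), let $\lambda$ be the area of $\Sigma_1$ and choose $\alpha$ with $d\alpha=-(e/\lambda)\pi^*\omega_\Sigma$. Then \eqref{eq:collar} equals $d((h-\lambda/e)\alpha)$. Near $h=0$ the Liouville field $(h-\lambda/e)\partial_h$ points in the direction of increasing $h_2$. Thus, for small $\delta$, the neighborhood $\{h_2\le\delta\}$ of $\Sigma_2$ in $Z_2$ and the subset $B=Z_1^\circ\cup\{0\le h_2\le\delta\}$ of $X$ have the same strongly convex boundary and the same complement. Resolving the singular points of the former by sufficiently small chains gives $P$. It is negative-definite because the chains are and because $\Sigma_2^2<0$ in $Z_2$.
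\end{proof}

\section{The building blocks}\label{sec:blocks}

For $m=2,3$ we construct pairs $(U_m,C)$ and $(W_m,\Sigma)$ whose sum will be $X_m$. All contractions below produce cyclic quotient singularities, so they preserve projectivity \cite{artin}.

\subsection{A multisection of degree 3}

Let $f:\PP\to\PP$ be a rational map of degree 3 with four distinct critical values $c_1,\ldots,c_4$. Over $c_i$ there are a simple critical point $a_i$ and a regular point $b_i$. Choose standard loops $x_i$ around the $c_i$ with $x_1x_2x_3x_4=1$; paths are composed from left to right. The monodromies of the $x_i$ are transpositions, and they are not all equal. After a cyclic relabelling we may therefore number the sheets so that
$$x_1\mapsto(12),\qquad x_2\mapsto(23).$$

Let $C\subset\PP\times\PP$ be the graph of $f$, so that $C^2=6$, and fiber $\PP\times\PP$ over the target of $f$. The fiber $F_i$ over $c_i$ is tangent to $C$ at $a_i$. Blow up twice at $a_i$ to separate them, and call the exceptional curves $A_i$ and then $A_i'$. The fiber becomes the chain $(F_i,A_i',A_i)$, with weights $(-2,-1,-2)$ and multiplicities $(1,2,1)$. The curve $C$ meets $F_i$ at $b_i$ and $A_i'$ at $a_i$, transversally, and now $C^2=-2$. We modify such a fiber in one of two ways.

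\begin{itemize}
\item[(I)] Blow up $F_i\cap A_i'$. The fiber becomes a chain with weights $(-3,-1,-2,-2)$, whose $(-1)$-curve has multiplicity 3. Contract the other three curves. Then $a_i$ has type $\frac23$ and $b_i$ has type $\frac13$.
\item[(II)] Blow up $C\cap A_i'$, and then twice blow up the intersection of $A_i'$ with the newest exceptional curve. The chain $(F_i,A_i',A_i)$ now has weights $(-2,-4,-2)$. The new curves form a chain $(-2,-2,-1)$ running from $C$ to $A_i'$, with multiplicities $(2,4,6)$. Contract every component except the $(-1)$-curve. Then $a_i$ has type $\frac23$ and $b_i$ has type $\frac7{12}$.
\end{itemize}

Let $U_3$ be the result of applying (I) to all four fibers. Let $U_2$ be the result of applying (I) over $c_1,c_2,c_3$ and (II) over $c_4$.

\begin{lemma}\label{lem:U}
The surface $U_m$ has $b_1=0$, $\chi=4$ and $\sigma=0$, and $K_{U_m}+C$ is ample. Moreover $C^2=2$ in $U_3$ and $C^2=\frac54$ in $U_2$.
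\end{lemma}

\begin{proof}
The surface is rational and its fibers are irreducible, so $b_1=0$ and $H_2(U_m;\mathbb{Q})$ has as a basis $C$ and a regular fiber $F$. This gives $\chi$ and $\sigma$. In $U_3$ we have $C^2=-2+4$, and in $U_2$ we have $C^2=-3+3+\frac23+\frac7{12}$.

Since $C\cdot F=3$ and $(K+C)\cdot F=1$, we can write $K+C=\frac13C+\beta F$. Intersecting with $C$ gives $3\beta=\kappa(C)-\frac13C^2$, which is positive because $\kappa(C)\ge\frac{10}3$. The classes $C$ and $F$ are nef, $C$ is positive on every fiber, and $F$ is positive on every other irreducible curve. Hence $K+C$ is ample by Nakai's criterion.
\end{proof}

We give $U_m$ a K\"ahler form in the class $K_{U_m}+C$.

\subsection{A multisection of degree 5}

Let $V$ be the quotient of $\PP\times\PP$ by $(z,w)\mapsto(\zeta z,\zeta w)$, where $\zeta=e^{2\pi i/3}$. It is fibered by $z^3$. We write $F$ for a regular fiber and $\Phi_0,\Phi_\infty$ for the reduced fibers over $0,\infty$, which have multiplicity 3. Let $S_0$, $S_\infty$ and $T$ be the images of $\{w=0\}$, $\{w=\infty\}$ and $\{w^3=1\}$. These are disjoint spheres of square zero. The first two are sections, and $T$ is a cyclic triple cover of the base, branched over $0$ and $\infty$. The four singular points of $V$ lie on the sections and have the following types:
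\begin{equation}\label{eq:types}
\begin{array}{c|cc}
 & z=0 & z=\infty\\ \hline
S_0 & 1/3 & 2/3\\
S_\infty & 2/3 & 1/3
\end{array}
\end{equation}

Resolving the two points over $z=0$ turns that fiber into a chain
\begin{equation}\label{eq:chain}
(D_1,\Phi_0,D_2,D_3),\qquad\text{weights }(-3,-1,-2,-2),\qquad\text{multiplicities }(1,3,2,1).
\end{equation}
The curves $S_0$, $T$, $S_\infty$ meet it transversally in $D_1$, $\Phi_0$, $D_3$, respectively. The fiber over $\infty$ has the same description, with the sections interchanged.

Now blow up $T\cap\Phi_0$ and $D_2\cap D_3$ in \eqref{eq:chain}, and call the exceptional curves $E$ and $E'$. Both have multiplicity 3. Contract the chain $(D_1,\Phi_0,D_2)$, which now has weights $(-3,-2,-3)$, and the $(-3)$-curve $D_3$. Call the result $V'$. Over $z=0$ it has a point of type $\frac5{12}$ on $S_0$ and a point of type $\frac13$ on $S_\infty$.

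\begin{lemma}\label{lem:V}
The class $L=K+S_0+S_\infty+T+F$ is ample on both $V$ and $V'$.
\end{lemma}

\begin{proof}
The surface $V$ is toric with $-K=S_0+S_\infty+\Phi_0+\Phi_\infty$. So $L=T+\frac13F$, which is ample. To obtain $V'$ we blew up one node and one smooth point of the toric boundary, so on $V'$ we have $-K=S_0+S_\infty+E'+\Phi_\infty$. Since $F=3\Phi_\infty=3E+3E'$ in homology,
$$L=T+E+\tfrac13F.$$
On $V'$ we have $T^2=-1$, $T\cdot E=1$ and $T\cdot E'=0$. The inverse of the intersection matrix of $(-3,-2,-3)$ has middle entry $-\frac34$, so $E^2=-\frac14$, and then $E\cdot F=0$ gives $E\cdot E'=\frac14$. Thus $L$ takes the values $1,\frac34,\frac14,3$ on $T,E,E',F$. In particular $L^2>0$, and $L$ is positive on $T$ and on all fiber components. Any other irreducible curve meets $F$ positively and $T+E$ nonnegatively. Nakai's criterion applies.
\end{proof}

Give $V$ and $V'$ K\"ahler forms in the class $L$, so that $F$ has area 3 in both. We form two symplectic fiber sums
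$$W=V\#_FV,\qquad W_2=V'\#_FV,$$
with the following gluing. The base of the sum is a union of two disks, and we take a base point on their common boundary. Let $p,q$ be standard loops around $z=\infty,0$ in the first disk, and let $r,s$ be standard loops around $z=0,\infty$ in the second, with $pqrs=1$. In the first summand, the fiber over the base point meets $T$ in three points and the sections in two. Number the former $1,2,3$, so that the lift of $q$ starting at 3 ends at 1, and number the latter $4,5$. Glue by an area-preserving map of the fiber that sends
$$1\ \text{ into }S_0,\qquad 2\ \text{ into }S_\infty,\qquad 3,4,5\ \text{ into }T$$
in the second summand. The sum takes place away from the singular points. By the relative form of the symplectic sum (\cite[Theorem 1.4]{gompf}, \cite[Section 2]{ms}), the six curves join to form a symplectic surface $\Sigma$, and their areas and self-intersections add. They are six spheres joined along a tree, so $\Sigma$ is a sphere. It is a five-sheeted cover of the base, branched only at the four special fibers. The monodromy group is $\langle(123),(345)\rangle=A_5$.

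\begin{lemma}\label{lem:W}
The pairs $(W,\Sigma)$ and $(W_2,\Sigma)$ satisfy $b_1=0$ and $[\omega]=K+\Sigma$. The triple $(\chi,\sigma,\Sigma^2)$ is $(4,0,0)$ for $W$ and $(5,-1,-\frac54)$ for $W_2$.
\end{lemma}

\begin{proof}
The resolution of either orbifold is, smoothly, a blowup of a sphere bundle over $S^2$. Hence $b_1=0$, and a basis for rational second homology is $\Sigma,F$ in the case of $W$ and $\Sigma,E,E'$ in the case of $W_2$. This gives $\chi$ and $\sigma$. In $W$ all six curves have square zero. In the resolution of $W_2$ the four sections and the first copy of $T$ have square $-1$, so $\Sigma$ has square $-5$ there. In $W_2$ itself, $\Sigma^2=-5+3+\frac5{12}+\frac13=-\frac54$.

The classes $[\omega]$ and $K+\Sigma$ both agree with $L$ on fiber components. Each of the six curves $S$ has area $\kappa(S)+F\cdot S$. The terms $F\cdot S$ add up to 10, and each of the five connected sums raises the total of $\kappa$ by 2. So $\Sigma$ has area $\kappa(\Sigma)=(K+\Sigma)\cdot\Sigma$.
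\end{proof}

Finally, let $(W_3,\Sigma)$ be the blowup of $(W,\Sigma)$ at two points of $\Sigma$ that lie in regular fibers. It has $(\chi,\sigma,\Sigma^2)=(6,-2,-2)$.

\subsection{Fundamental groups}

Let $Z$ be one of $U_m$, $W_m$, and let $\mu\in\pi_1(Z^\circ)$ be a meridian of the multisection. Let $\Pi_Z$ be the fundamental group of the base minus its four special points. Thus $\Pi_{U_m}=\langle x_1,\ldots,x_4\mid x_1x_2x_3x_4\rangle$ and $\Pi_{W_m}=\langle p,q,r,s\mid pqrs\rangle$.

\begin{lemma}\label{lem:base}
There is a surjection $\Pi_Z\to\pi_1(Z^\circ)/\langle\!\langle\mu\rangle\!\rangle$ that takes the projection of a loop in the multisection to the class of a pushoff of that loop. It kills $x_1^3$ and $x_2^3$ when $Z=U_m$, and it kills $p^3,q^3,r^3,s^3$ when $Z=W_m$.
\end{lemma}

\begin{proof}
The target is the fundamental group of the smooth locus of $Z$. The complement of the four special fibers is a sphere bundle, blown up twice when $Z=W_3$, so the projection identifies its fundamental group with $\Pi_Z$. Putting back the smooth points of the special fibers adds no generators. A component of multiplicity $n$ kills the $n$th power of the corresponding loop in the base.
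\end{proof}

\begin{lemma}\label{lem:mu}
We have $\mu^3=1$ in $\pi_1(U_2^\circ)$, $\mu^5=1$ in $\pi_1(W_2^\circ)$, and $\mu=1$ in $\pi_1(W_3^\circ)$.
\end{lemma}

\begin{proof}
In $W_3$ an exceptional sphere meets $\Sigma$ once, so $\mu=1$.

Let $N$ be a fibered neighborhood of the fiber over $c_1$ in $U_2$, or of the fiber $E\cup E'$ in $W_2$, with the multisection removed. We claim that $\pi_1(N)$ is cyclic. In the resolution, the fiber and the branches of the multisection form a tree. By Mumford's presentation \cite{mumford}, $\pi_1(N)$ is generated by the meridians $\nu(D)$ of these curves. For each sphere $D$ of square $-d$, the element $\nu(D)^d$ is the product, in some order, of the meridians of the neighbors of $D$. The meridians of the uncontracted fiber components are trivial.

For $U_2$, put $g=\nu(A_1)$. The relations at $A_1$ and at the $(-1)$-curve give $\nu(A_1')=g^2$ and $\nu(F_1)=g^{-2}$. The relations at $A_1'$ and $F_1$ then show that the two branches of $C$ have meridians $g^3$ and $g^{-6}$. For $W_2$, put $g=\nu(D_2)$. The relations at $D_2,\Phi_0,D_1,E,E',D_3$ give, in turn,
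$$\nu(\Phi_0)=g^3,\quad \nu(D_1)=g^5,\quad \nu(S_0)=g^{12},\quad \nu(T)=g^{-3},\quad \nu(D_3)=g^{-1},\quad \nu(S_\infty)=g^{-3}.$$
This proves the claim.

Take a regular fiber in $N$. It is a sphere with $n=3$ or $5$ punctures, and by the claim its fundamental group has abelian image in $\pi_1(Z^\circ)$. The punctures therefore determine elements $\mu_1,\ldots,\mu_n$ that do not depend on paths in the fiber. They are conjugate to $\mu$, and their product is 1. Conjugation by a lift of a loop in the base permutes them according to the monodromy of the multisection. Two of the punctures lie on the same local branch of the multisection, so their meridians are conjugate in $\pi_1(N)$, and hence equal. The monodromy groups $S_3$ and $A_5$ are 2-transitive, so all the $\mu_j$ are equal. Thus $\mu^n=1$.
\end{proof}

\section{Symplectic exotic $\CP\#2\CPb$ and $\CP\#3\CPb$}\label{sec:exotic}

\subsection{The matching}

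Consider an oriented disk with four marked points and a base point on its boundary. Call four based loops a \textit{basis} if they are freely homotopic, in the punctured disk, to small positive circles around the four different marked points, and their product is the boundary. By Artin's characterization of braid automorphisms \cite[Theorem 1.9]{birman}, any basis of one such disk is carried to any basis of another by an orientation-preserving diffeomorphism. We describe a disk with a basis in each of $C$ and $\Sigma$, naming loops by their projections.

In the base of $U_m$, take the disk containing $c_1,c_2$ with boundary $x_1x_2$. Its preimage in $C$ is connected and has Euler characteristic 1, so it is a disk. Put the base point on sheet 2. The loops
\begin{equation}\label{eq:gamma}
\gamma_1=x_1^2,\qquad\gamma_2=x_1^{-1}x_2x_1,\qquad\gamma_3=x_2^2,\qquad\gamma_4=x_2^{-1}x_1x_2
\end{equation}
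encircle $a_1,b_2,a_2,b_1$, which have types $\frac23,\frac13,\frac23,\frac13$. Their product is the boundary $(x_1x_2)^3$, so they form a basis.

In $\Sigma$, take the part of $T$ in the first summand together with the parts of $S_0$ and $S_\infty$ in the second. This is a three-holed sphere with two holes capped off, so it is a disk. Its boundary is the lift of $pq$ to sheet 3, where we put the base point. The loops
\begin{equation}\label{eq:delta}
\delta_1=qrq^{-1},\qquad\delta_2=qsq^{-1},\qquad\delta_3=q^{-1}sq,\qquad\delta_4=q^{-1}s^{-1}rsq
\end{equation}
encircle the points $z=0,\infty$ of $S_0$ and the points $z=\infty,0$ of $S_\infty$. By \eqref{eq:types} these have types $\frac13,\frac23,\frac13,\frac23$. Since $rs=q^{-1}p^{-1}$, the identity
$$p^3\,\delta_1\delta_2\,q^3\,\delta_3\delta_4=p^3q(rs)q(rs)q=pq$$
holds in $\Pi_{W_m}$. It therefore holds in our disk with all its points in the special fibers removed, whose fundamental group injects into $\Pi_{W_m}$. The loops $p^3$ and $q^3$ encircle the two ramification points of $T$, which are smooth points of $W_m$. Filling in these two points shows that the $\delta_j$ form a basis.

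Choose a diffeomorphism between the two disks that takes $\gamma_j$ to $\delta_j$ for each $j$. Extend it over the complementary disks so that $a_3,b_3$ go to the singular points over $z=\infty$ in the first summand, and $a_4,b_4$ go to those over $z=0$, each to the point of complementary type. For $m=2$, the types $\frac23,\frac7{12}$ of $a_4,b_4$ are paired with $\frac13,\frac5{12}$. After an isotopy near the cone points, this is a matching $\varphi:C\to\Sigma$. Note that for every $i$, the points $\varphi(a_i)$ and $\varphi(b_i)$ lie in one fiber. By Lemmas \ref{lem:U} and \ref{lem:W} the self-intersections cancel, so we may define
$$X_m=U_m\#_\varphi W_m,\qquad m=2,3.$$

\subsection{The homeomorphism and diffeomorphism types}

\begin{proposition}\label{prop:homeo}
$X_m$ is homeomorphic to $\CP\#m\CPb$.
\end{proposition}

\begin{proof}
Let $G=\pi_1(X_m)$. The gluing identifies the two meridians up to inversion, so $\mu=1$ in $G$ by Lemma \ref{lem:mu}. By Lemma \ref{lem:base} and van Kampen's theorem, $G$ is generated by the $x_i$ and $p,q,r,s$, we have
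$$x_1^3=x_2^3=p^3=q^3=r^3=s^3=pqrs=1,$$
and every loop in $C$ equals its image under $\varphi$. In particular $\gamma_j=\delta_j$.

The loops in $C$ form a subgroup of index 3 in $\Pi_{U_m}$ that does not contain $x_1$. Together with $x_1$ they therefore generate $\Pi_{U_m}$. Since $x_1=\gamma_1^{-1}$ in $G$, every $x_i$ is represented in $G$ by a loop in $C$. Hence $G$ is generated by $q,r,s$.

Substituting $x_1=\gamma_1^{-1}$ and $x_2=\gamma_3^{-1}$ into \eqref{eq:gamma} gives
\begin{equation}\label{eq:rel}
\delta_2=\delta_1\delta_3^{-1}\delta_1^{-1},\qquad\delta_4=\delta_3\delta_1^{-1}\delta_3^{-1}.
\end{equation}
Write $\bar r=qrq^{-1}$ and $\bar s=qsq^{-1}$. Since $q^{-2}=q$, the four elements $q^{-1}\delta_jq$ are $r$, $s$, $\bar s$ and $\bar s^{-1}\bar r\bar s$. Thus \eqref{eq:rel} becomes
$$\bar s=r^{-1}s^{-1}r,\qquad \bar r=\bar s^{2}r^{-1}\bar s^{-2}=\bar s^{-1}r^{-1}\bar s=r^{-1}sr^{-1}s^{-1}r.$$
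In terms of $t=s^{-1}rq$, these equations say that
$$tst^{-1}=s^{-1},\qquad trt^{-1}=r^{-1}.$$
As $G$ is generated by $r,s,t$, the element $t^2$ is central.

We now work in $H=G/\langle t^2\rangle$. Cubing $q=r^{-1}st$ gives $1=(r^{-1}s)(rs^{-1})(r^{-1}s)\,t$. Hence $t=r^{-1}srs^{-1}r^{-1}s$, and $H$ is generated by $r$ and $s$. Since $t=rtr$, we also have $t=srs^{-1}r^{-1}sr$. Consequently
$$p^{-1}=qrs=r^{-1}s\,r^{-1}s^{-1}\,t=r^{-1}sr^{-1}s^{-1}\cdot srs^{-1}r^{-1}sr=rsr .$$
This is conjugate to $r^2s=r^{-1}s$, so $(r^{-1}s)^3=1$. Thus $H$ is a quotient of the Euclidean triangle group $(3,3,3)$ and is solvable. But $r$ and $s$ have order dividing 3 and are conjugate to their inverses, so $H$ has trivial abelianization. Therefore $H$ is trivial.

It follows that $G=\langle t^2\rangle$ is abelian. Then $r=s=1$, and $G$ is generated by $p=q^{-1}$. The loops in $C$ around $a_3$ and $b_3$ give the relations $x_3^2=p$ and $x_3=p$. Hence $p=1$, and $X_m$ is simply connected.

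By Lemma \ref{lem:sum}(1), $\chi(X_m)=3+m$ and $\sigma(X_m)=1-m$. The intersection form is indefinite, and it is odd because its signature is not divisible by 8. The proposition now follows from Freedman's theorem \cite{freedman}.
\end{proof}

\begin{proposition}\label{prop:exotic}
$X_m$ is minimal and is not diffeomorphic to $\CP\#m\CPb$.
\end{proposition}

\begin{proof}
The canonical class $K$ of $X_m$ has $K^2=2\chi+3\sigma=9-m>0$. By Lemmas \ref{lem:sum}(2), \ref{lem:U} and \ref{lem:W}, the form on $X_2$ satisfies $[\omega]=K$. An exceptional symplectic sphere would have area $-1$, so there is none.

For $X_3$, let the two exceptional spheres of $W_3$ have area $\epsilon$. The class $K_{W_3}+\Sigma$ is the pullback of $K_W+\Sigma$, so it is the limit of the symplectic class of $W_3$ as $\epsilon\to0$. The factor by which we must rescale $U_3$ tends to 1. Hence the symplectic class of $X_3$ tends to $K$, by Lemma \ref{lem:sum}(2). Since $K^\perp$ is negative-definite, only finitely many integral classes $A$ satisfy $A^2=K\cdot A=-1$. For small $\epsilon$ they all have negative area, so $X_3$ is minimal.

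In both cases we have found a symplectic form with $K\cdot[\omega]>0$. By a theorem of Li and Liu \cite{ll}, used in the same way in \cite{park}, every symplectic form on $\CP\#m\CPb$ with $2\le m\le9$ has $K\cdot[\omega]<0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}

Let $R$ be the resolution of $W_2$. The orbifold $W_2$ has four points of type $\frac13$, three of type $\frac23$, and one of type $\frac5{12}$, and we saw in Lemma \ref{lem:W} that $\Sigma^2=-5$ in $R$. So the plumbing in Lemma \ref{lem:sum}(3) is the tree $P$ of the theorem. The manifold $R$ is a blowup of a sphere bundle over $S^2$, with $b_2(R)=3+13$. Hence $R$ is diffeomorphic to $\CP\#15\CPb$.

By Lemma \ref{lem:sum}(3), $X_2=(R\setminus\operatorname{int}P)\cup B$, where $B\cong U_2^\circ$ is a strong filling of $\partial P$. We have $\chi(B)=2$ and $H_3(B;\mathbb{Q})\cong H^1(U_2,C;\mathbb{Q})=0$. The rational intersection form of $B$ is that of $C^\perp\subset H_2(U_2;\mathbb{Q})$, which is negative-definite. Also $B$ is minimal, because it lies in $X_2$. Thus $B$ is a 2-replacement of $P$, and Propositions \ref{prop:homeo} and \ref{prop:exotic} give the remaining assertions.\qed

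\section{Proof of Theorem \ref{thm:three}}\label{sec:rbd}

\subsection{Rational blowdowns across the sum}

The next lemma shows that a rational blowdown can create a matched pair of singular points together with one blowup on the sphere. Its proof uses Symington's almost toric descriptions of the blowup and the rational blowdown \cite{sym3}; see also \cite[Chapter 9]{evans}. The transfer of a blowup from one side of a sum to the other goes back to \cite{gompf,ms}, and a related passage between Wahl singularities and orbifold normal crossings appears in \cite{hacking}.

\begin{lemma}\label{lem:key}
Let $\varphi$ be a matching between pairs $(Z_1,\Sigma_1)$ and $(Z_2,\Sigma_2)$ with $\Sigma_1^2+\Sigma_2^2=1$. Let $y_1\in\Sigma_1$ be a point of order 3, and put $y_2=\varphi(y_1)$. Let $\widetilde Z_i$ be the resolution of $Z_i$ at $y_i$ alone, and let $\widehat Z_i$ be the blowup of $Z_i$ at a smooth point of $\Sigma_i$. Then, after a deformation, $\widetilde Z_1\#_\varphi\widetilde Z_2$ contains a symplectic $(-5,-2)$ plumbing whose rational blowdown is deformation equivalent to both $Z_1\#_\varphi\widehat Z_2$ and $\widehat Z_1\#_\varphi Z_2$.
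\end{lemma}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=1.1]
\fill[gray!15] (-2.7,0.9)--(-0.9,0.3)--(0.3,0.3)--(0.9,0.6)--(2.4,1.6)--(2.4,2)--(-2.7,2)--cycle;
\draw[thick] (-2.7,0.9)--(-0.9,0.3)--(0.3,0.3)--(0.9,0.6)--(2.4,1.6);
\foreach \x/\y in {-0.9/0.3,0.3/0.3,0.9/0.6}{\fill (\x,\y) circle (1.3pt);}
\draw[dotted,thick] (0,0.3)--(0,2) node[above]{\small $h=0$};
\node at (-0.35,0.03) {\small $-5$};
\node at (0.8,0.2) {\small $-2$};
\begin{scope}[xshift=6.3cm]
\fill[gray!15] (-2.7,0.9)--(0,0)--(2.4,1.6)--(2.4,2)--(-2.7,2)--cycle;
\draw[thick] (-2.7,0.9)--(0,0)--(2.4,1.6);
\draw[dashed] (0,0)--(0,0.8);
\node at (0,0.8) {$\times$};
\draw[dotted,thick] (-0.3,0.1)--(-0.3,2) node[above]{\small $h=-\delta$};
\end{scope}
\end{tikzpicture}
\caption{The base before and after the rational blowdown.}\label{fig:base}
\end{figure}

\begin{proof}
The statement is symmetric, so assume that $y_1$ has type $\frac13$. Rescale so that $\Sigma_1$ and $\Sigma_2$ have equal area. By the equivariant Darboux theorem, $y_1$ and $y_2$ have toric neighborhoods whose moment images are neighborhoods of the origin in
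$$\Delta_1=\{(h,k):h\le0,\ k\ge-h/3\},\qquad \Delta_2=\{(h,k):h\ge0,\ k\ge2h/3\},$$
with $\Sigma_i$ over the vertical edge. We choose the collars \eqref{eq:collar} compatibly with these charts, orienting $h$ so that it is negative on the side of $Z_1$. Isotope $\varphi$ to preserve the toric coordinates near $y_1$.

For small $\epsilon$, resolve $y_1$ by cutting along $k=\epsilon$, and resolve $y_2$ by cutting along $k=\epsilon$ and $k=(h+\epsilon)/2$. The two spheres still have equal area, and their squares now add up to zero. After a gauge transformation, the lift of $\varphi$ is the toric identification near these points. Then $\widetilde Z_1\#_\varphi\widetilde Z_2$ contains a toric open set with moment image
$$k\ge\max\{-h/3,\ \epsilon,\ (h+\epsilon)/2,\ 2h/3\}$$
near the origin, as on the left of Figure \ref{fig:base}. The inward normals of its edges are $(1,3)$, $(0,1)$, $(-1,2)$, $(-2,3)$. Since
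$$(1,3)+(-1,2)=5\,(0,1),\qquad (0,1)+(-2,3)=2\,(-1,2),$$
the two compact edges form a symplectic $(-5,-2)$ plumbing.

Let $X$ be its rational blowdown. Its base is the wedge $\Delta_1\cup\Delta_2$ with one node, joined to the vertex by a cut along the eigenline. The shear $(h,k)\mapsto(h,k+h)$ takes the edge direction $(3,-1)$ to the edge direction $(3,2)$, so the eigenline is vertical. Therefore $h$ is still well defined near $\{h=0\}$ in $X$, and it generates a circle action whose only fixed point lies over the node.

Cut $X$ along $h=-\delta$, for small $\delta>0$. This expresses $X$ as a sum of two pairs. The one coming from $h\le-\delta$ is $Z_1$ with a thin neighborhood of $\Sigma_1$ collapsed, which is a deformation of $(Z_1,\Sigma_1)$. The base of the other has a node whose eigenline is parallel to the vertical edge and at distance $\delta$ from it. This is the almost toric picture of a blowup of size $\delta$ at a point of the sphere over that edge. Blowing down gives a pair with local moment image $\{h\ge-\delta,\ k\ge2h/3\}$, which agrees with $Z_2$ where $h>0$. Moving the level of the cut from $-\delta$ to $0$ deforms it to $(Z_2,\Sigma_2)$.

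The identification of the two spheres has not changed outside a disk containing a single cone point, so it is isotopic to $\varphi$. Hence $X$ is deformation equivalent to $Z_1\#_\varphi\widehat Z_2$. Cutting along $h=\delta$ gives $\widehat Z_1\#_\varphi Z_2$ in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}

By Propositions \ref{prop:homeo} and \ref{prop:exotic}, it remains to reach $X_3$ by rational blowdowns. Read backwards, Lemma \ref{lem:key} spends one blowup on $\Sigma$ to resolve one matched pair of points. There are eight pairs, and $W_3$ has only two such blowups. However, each fiber of $W$ that we resolve supplies two more.

Indeed, consider a resolved fiber \eqref{eq:chain} of $W$. The $(-1)$-curve $\Phi_0$ meets $\Sigma$ once, transversally. After it is blown down, $D_2$ is a $(-1)$-curve that meets $\Sigma$ once, transversally, and we can blow it down as well. Call this process, a resolution followed by two blowdowns, \textit{reducing} the fiber. It can be carried out in the projective summand before forming the fiber sum. It leaves $\Sigma$ embedded and raises $\Sigma^2$ by $-1+2=1$.

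For $0\le j\le4$, let $U^{(j)}$ be $U_3$ with $a_i$ and $b_i$ resolved for all $i\le j$. Let $W^{(j)}$ be $W$ with the fiber through $\varphi(a_i)$ and $\varphi(b_i)$ reduced for all $i\le j$. Let $Q^{(j)}$ be the result of blowing up $W^{(j)}$ twice at smooth points of $\Sigma$. Then $C^2=2-j$ in $U^{(j)}$ and $\Sigma^2=j-2$ in $Q^{(j)}$, so we can form
$$M_j=U^{(j)}\#_\varphi Q^{(j)}.$$
By definition $M_0=X_3$.

Let $j\ge1$. Up to deformation, $Q^{(j)}$ is the resolution of $W^{(j-1)}$ at $\varphi(a_j)$ and $\varphi(b_j)$, since the two blowups can be taken to undo the last two blowdowns. The squares of the spheres in $U^{(j-1)}$ and $W^{(j-1)}$ add up to 2. Apply Lemma \ref{lem:key} at $b_j$, with $a_j$ and $\varphi(a_j)$ kept resolved, and then apply it at $a_j$. Each time, put the new blowup on the second summand. This shows that two rational blowdowns of $(-5,-2)$ take $M_j$ to $M_{j-1}$, up to deformation. So eight of them take $M_4$ to $X_3$.

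Finally we identify $M_4$. Both of its summands are manifolds. The first is $\PP\times\PP$ blown up 12 times, so $U^{(4)}\cong\CP\#13\CPb$, and $C$ is a $(-2)$-sphere in it. The second has $b_2(Q^{(4)})=2+12-8+2=8$ and contains the symplectic sphere $\Sigma$ of square 2. By McDuff's theorem \cite[Theorem 1.4]{mcduff}, blowing down a maximal disjoint collection of exceptional spheres in the complement of $\Sigma$ turns $Q^{(4)}$ into a sphere bundle over $S^2$ with $\Sigma$ as a section. Thus $(Q^{(4)})^\circ$ is the disk bundle of Euler number $-2$ blown up six times. The gluing map is an isomorphism of circle bundles, so it extends over the disk bundle. Therefore
$$M_4\cong U^{(4)}\#6\CPb\cong\CP\#19\CPb,$$
which completes the proof.\qed

\end{document}
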